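\documentclass[11pt]{amsart}
\usepackage{amssymb}
\usepackage[margin=2.8cm]{geometry}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\DD}{\mathbb D}
\newcommand{\Li}{\mathrm L}
\newcommand{\T}{\mathcal T}
\newcommand{\V}{\mathcal V}
\newcommand{\F}{\mathcal F}
\newcommand{\C}{\mathcal C}
\newcommand{\A}{\mathbf A}
\newcommand{\eps}{\varepsilon}
\DeclareMathOperator{\ran}{ran}
\DeclareMathOperator{\supp}{supp}

\title[A reaction-diffusion equation without an inertial manifold]
{A scalar reaction-diffusion equation on a smooth domain in $\R^3$ without an inertial manifold}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
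We construct a bounded domain $\Omega\subset\R^3$ of class $C^\infty$ and a compactly supported $C^\infty$-function $f$ such that the global attractor of
\[
\begin{aligned}
u_t-\Delta u&=f(x,u), && x\in\Omega,\ t\in[0,\infty[,\\
u(x,t)&=0, && x\in\partial\Omega,\ t\in[0,\infty[
\end{aligned}
\]
lies in no finite-dimensional Lipschitz submanifold of the phase space. The flow on this attractor is not bi-Lipschitz conjugate to the flow of any Lipschitzian ordinary differential equation.
\end{abstract}
\maketitle

\section{Introduction}

This paper is concerned with the finite-dimensional reduction of scalar parabolic equations
\begin{equation}\label{eq}
\begin{aligned}
u_t-\Delta u&=f(x,u), && x\in\Omega,\ t\in[0,\infty[,\\
u(x,t)&=0, && x\in\partial\Omega,\ t\in[0,\infty[,
\end{aligned}
\end{equation}
where $\Omega$ is open in $\R^3$. Prizzi and Rybakowski \cite{PR} proved that, for dissipative $f$ of subcritical growth and for every $\Omega$, equation \eqref{eq} generates a semiflow $\pi$ on $H^1_0(\Omega)$ with a global attractor $\mathcal A$. Under similar assumptions Prizzi \cite{P} showed that $\mathcal A$ has finite Hausdorff dimension. Behind such results stands the expectation that, for large times, \eqref{eq} behaves like a finite system of ordinary differential equations. The precise form of this expectation is the existence of an \emph{inertial manifold}, i.e.\ of a finite-dimensional, positively invariant and exponentially attracting Lipschitz submanifold containing $\mathcal A$.

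The construction of Foias, Sell and Temam \cite{FST} requires large gaps in the spectrum of the Laplacian. Such gaps exist on an interval, but are not to be expected in dimension three. In \cite{MS} Mallet-Paret and Sell discovered that \emph{scalar} equations can do without them: on the three-dimensional cube, every sufficiently smooth dissipative $f$ admits an inertial manifold. Their principle of spatial averaging has been verified for only a few further domains (see \cite{R3,Z}). The question whether their theorem holds on general bounded domains in $\R^3$ has remained open.

The known counterexamples concern either stronger notions or other equations. Mallet-Paret, Sell and Shao \cite{MSS} excluded \emph{normally hyperbolic} inertial manifolds for a scalar equation on the four-dimensional cube, and Romanov \cite{R2,R3} did so for systems on the three-dimensional cube. Eden, Kalantarov and Zelik \cite{EKZ} excluded Lipschitz manifolds for abstract equations with nonlocal nonlinearities. Their idea is to pass the difference of two solutions from one mode to the next, so that it decays faster than any exponential; this violates the criteria of Romanov \cite{R1}. Kostianko and Zelik \cite{KZ} realized this mechanism in a system of eight reaction-diffusion-advection equations on the circle. These constructions use periodic orbits and nonsymmetric linearizations. Equation \eqref{eq} offers neither, since it is a gradient flow whose linearizations are Schr\"odinger operators with real potentials.

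We show that the answer to the above question is nevertheless negative, even for a smooth domain and a smooth nonlinearity. The proof has three parts. First, we build a solid torus of revolution with randomly chosen, very flat ridges. On this domain one axially symmetric potential, of size at most $O(n^{-1/40})$, closes the $n$th spectral gap, for every large $n$. Here we use Huang's theorem \cite{Hu} on rational points near surfaces. Second, we construct an orbit of infinite length which tends to $0$ as slowly as we please, and along which the linearization runs through these closings in turn. Third, we unfold each closing into a conical intersection. A topological argument then produces a tangent vector to $\mathcal A$ which moves up one eigenvalue at every intersection.

Besides the idea from \cite{EKZ}, we borrow three others. Pol\'a\v cik and Rybakowski \cite{PoR} used a two-dimensional kernel and a nonanalytic nonlinearity to obtain orbits of infinite length. Slow motion along a curve of steady states is the method of Coron and Tr\'elat \cite{CT}. Climbing a spectrum through conical intersections is known from adiabatic quantum control \cite{BCMS}.

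\subsection*{Notation}
Smooth means $C^\infty$, up to the boundary. For functions, $|\cdot|_{L^2}$ and $\langle\cdot,\cdot\rangle$ are the norm and the scalar product of $L^2$. All differential operators carry Dirichlet conditions, and eigenvalues are repeated according to multiplicity. We write $u\pi t$ for the value at time $t$ of the solution starting at $u$. The letters $c$, $C$ denote positive constants which may change from line to line. A smooth function of $(\tau,x)$ is called \emph{negligible} if it and each of its derivatives are $O(\tau^{-j})$ as $\tau\to\infty$, uniformly in $x$, for every $j$.

\begin{definition}
A subset of a Banach space $X$ is a \emph{finite-dimensional Lipschitz submanifold} if, near each of its points, it is the graph of a Lipschitzian map from a subset of a finite-dimensional subspace of $X$ to a closed complement of that subspace.
\end{definition}

This includes all finite-dimensional $C^1$-submanifolds. No invariance is required. Our result reads as follows.

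\begin{theorem}\label{main}
There are a bounded domain $\Omega\subset\R^3$ with smooth boundary and a smooth function $f\colon\overline\Omega\times\R\to\R$ with compact support such that the global attractor $\mathcal A$ of \eqref{eq} contains points $u_n\ne u_n'$, tending to $0$ in $H^1_0(\Omega)$, with
\begin{equation}\label{ratio}
\frac{|u_n\pi1-u_n'\pi1|_{H^1}}{|u_n-u_n'|_{L^2}}\to0 .
\end{equation}
Moreover, both for $X=L^2(\Omega)$ and for $X=H^1_0(\Omega)$:
\begin{enumerate}
\item no finite-dimensional Lipschitz submanifold of $X$ contains $\mathcal A$; in particular, \eqref{eq} has no inertial manifold;
\item no bounded linear map $X\to\R^d$ is bi-Lipschitzian on $\mathcal A$;
\item no bi-Lipschitzian map of $\mathcal A\subset X$ into $\R^d$ takes the solutions of \eqref{eq} to solutions of an autonomous differential equation with locally Lipschitzian right-hand side.
\end{enumerate}
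\end{theorem}

Such an $f$ satisfies the hypotheses of \cite{PR}, so $\mathcal A$ exists and is the union of the bounded full solutions. We make no claim about planar domains or about analytic nonlinearities.

\section{Preliminaries}

Let $D$ be a bounded smooth domain whose closure lies in the half-plane $\{y=(r,z)\mid r>0\}$, and let $\Omega$ be obtained by rotating $D$ about the $z$-axis. We write $x=(y,\theta)\in D\times S^1$ and use the measure $dy\,d\theta$ on $\Omega$. The substitution $v=r^{1/2}u$ turns \eqref{eq} into
\begin{equation}\label{eqv}
v_t=\Li v+g(x,v),\qquad \Li=\Delta_y+r^{-2}\partial_\theta^2,
\end{equation}
where $g(x,v)=r^{1/2}f(x,r^{-1/2}v)+v/(4r^2)$. We work with \eqref{eqv} throughout.

The words \emph{even} and \emph{odd} refer to the reflection $\theta\mapsto-\theta$, and \emph{symmetric} means independent of $\theta$. For an even $V\in C(\overline\Omega)$ let $H(V)$ be the operator $-\Li-V$ \emph{restricted to odd functions}, and let $\lambda_1(V)\le\lambda_2(V)\le\dots$ be its eigenvalues. We say that \emph{gap $n$ is open} if $\lambda_n<\lambda_{n+1}$, and \emph{closed} otherwise. If it is open, $P_n$ denotes the spectral projection for $\lambda_1,\dots,\lambda_n$, and
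\[
\C_n=\{\,w\text{ odd}\mid |w-P_nw|_{L^2}\le\tfrac1{10}|P_nw|_{L^2}\,\}.
\]
If $V$ is symmetric, expansion in $\sin m\theta$ shows that $H(V)$ is the direct sum of the operators
\[
H_m(V)=-\Delta_y+m^2r^{-2}-V\quad\text{on }L^2(D),\qquad m\ge1 .
\]

We use unique continuation for second order elliptic equations with smooth coefficients, both from open sets and from Cauchy data. We also use the following fact from \cite{K}. If $V$ depends smoothly on parameters, then an isolated group of $d$ eigenvalues is, locally, the spectrum of a smooth symmetric $d\times d$ matrix, the \emph{reduced matrix}. At a parameter where the $d$ eigenvalues coincide, the derivative of this matrix represents the form $\phi\mapsto-\int\dot V\phi^2$ on the eigenspace.

We shall consider odd solutions of the mutually adjoint equations
\begin{equation}\label{lin}
w_t=\Li w+\V(t)w,\qquad -\psi_t=\Li\psi+\V(t)\psi,
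\end{equation}
where $\V$ is smooth and even. The first is solved forward and the second backward in time, and $\langle w,\psi\rangle$ does not depend on $t$.

\begin{lemma}\label{cone}
Let $V_\xi(\tau)$ be even potentials, depending smoothly on $(\tau,\xi)\in\R^2$. Let $\tau$ range over a compact interval and $\xi$ over a compact set, and suppose that gap $i$ is always open. There is a $C$ such that the following holds for all small $\delta$. If $|\dot\tau(t)|\le\delta$ and $|\V(t)-V_\xi(\tau(t))|\le\delta$, then the sets $\C_i\setminus\{0\}$ belonging to $V_\xi(\tau(t))$ are forward invariant for $w$ and backward invariant for $\psi$. In these sets
\begin{equation}\label{growth}
\tfrac d{dt}\log|P_iw|_{L^2}\ge-\lambda_i-C\delta .
\end{equation}
\end{lemma}

\begin{proof}
The operators $\partial_\tau P_i$ are uniformly bounded. Hence, with $Q_i=1-P_i$,
\[
\tfrac12\tfrac d{dt}|P_iw|_{L^2}^2\ge-\lambda_i|P_iw|_{L^2}^2-C\delta|w|_{L^2}^2,\qquad
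\tfrac12\tfrac d{dt}|Q_iw|_{L^2}^2\le-\lambda_{i+1}|Q_iw|_{L^2}^2+C\delta|w|_{L^2}^2 .
\]
The first inequality gives \eqref{growth}, so $w$ cannot reach $0$ inside the cone. For small $\delta$ the two inequalities show that $|P_iw|^2_{L^2}-100|Q_iw|^2_{L^2}$ has positive derivative at every nonzero boundary point of $\C_i$. For $\psi$, reverse time.
\end{proof}

\begin{lemma}\label{miranda}
Let $G\colon[-1,1]^d\to\R^d$ be continuous. Suppose that, for each $n$, we have $\xi_nG_n(\xi)>0$ whenever $|\xi_n|=1$ and $G_i(\xi)=0$ for all $i<n$. Then $G$ has a zero.
\end{lemma}

\begin{proof}
Set $\widetilde G_n=G_n+C\xi_n\sum_{i<n}|G_i|$. By compactness, $\xi_n\widetilde G_n>0$ on the faces $|\xi_n|=1$ if $C$ is large. By the Poincar\'e--Miranda theorem $\widetilde G$ has a zero. Induction on $n$ shows that this is a zero of $G$.
\end{proof}

\begin{lemma}\label{tangent}
Let $f$ be smooth with compact support. Let $v$ be a bounded full solution of \eqref{eqv} which converges uniformly as $t\to-\infty$. Let $w$ be a full solution of the linearization along $v$, with $|w(t)|_{H^1}\le Ce^{\mu t}$ for $t\le0$ and some $\mu>0$. Then for small $h$ there are bounded full solutions $v_h$ of \eqref{eqv} such that $(v_h(t)-v(t))/h\to w(t)$ in $H^1_0$ as $h\to0$, for every $t$.
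\end{lemma}

\begin{proof}
Let $V_-$ be the limit of $\partial_vg(x,v(t))$ as $t\to-\infty$. Decreasing $\mu$, we may assume that it is not an eigenvalue of $\Li+V_-$ on $L^2(\Omega)$. On $]-\infty,t_0]$ use the norms $\sup e^{-\mu t}|\cdot|_{L^2}$ and $\sup e^{-\mu t}|\cdot|_{H^1}$. The operator $\partial_t-\Li-V_-$ has a right inverse which is bounded from the first norm to the second, uniformly in $t_0$: integrate the modes with eigenvalue below $\mu$ from $-\infty$, and the others from $t_0$. Hence the linearization along $v$ has such a right inverse if $-t_0$ is large.

The Taylor remainder of $g$ is quadratically small from $H^1_0\subset L^4$ to $L^2$. The contraction principle therefore gives solutions $v_h=v+hw+O(h^2)$ on $]-\infty,t_0]$. Continue them by the semiflow, which is of class $C^1$ (see \cite{He}).
\end{proof}

\section{Some linear estimates}

In this section we construct $D$. Start with the rectangle $]\frac1{10},1[\times]-3,3[$ and round off its corners smoothly, within distance $\frac1{20}$ of the vertices. Replace the segment $\{r=1,\ |z|\le2\}$ of the boundary by a smooth graph $r=d(z)$, where $\frac9{10}\le d\le1$. We take $d=1$ for $z\le0$. On $[1,2]$ we fix $d$ so that it equals $1$ near the endpoints and
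\begin{equation}\label{dent}
d'(z_0)=0,\quad d''(z_0)\ge1\qquad\text{for some }z_0\in\,]1,2[ .
\end{equation}

On $[0,1]$ the function $d$ is random. For an integer $q$ we always write
\[
T=2^q,\qquad \kappa=2^{-\sqrt q}.
\]
Let $q_0$ be large. Choose pairwise disjoint intervals in $]0,1[$, namely $q^2$ intervals of length $q^{-4}$ for every $q\ge q_0$. To each of them attach parameters
\[
\alpha\in[1,1+\kappa],\qquad\omega\in[T^{-3/4},2T^{-3/4}],
\]
all parameters being independent and uniformly distributed. Fix a smooth $\chi\colon\R\to[0,1]$ with support in $]-\frac12,\frac12[$ and equal to $1$ on $[-\frac14,\frac14]$. On the interval with centre $z_*$ set
\[
d(z)=1-\chi\bigl(q^4(z-z_*)\bigr)\Bigl(1-\alpha^{-1}\bigl(1+\omega^2(z-z_*)^2\bigr)^{-1/2}\Bigr),
\]
and set $d=1$ on the rest of $[0,1]$. The $C^l$-norm of $1-d$ on such an interval is $O(q^{4l}\kappa)$, which tends to $0$. Hence $d$ is smooth for all values of the parameters.

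For $m\ge1$ let $\psi_m(t)=t^{1/2}J_\nu(t)$, where $J_\nu$ is the Bessel function of order $\nu=(m^2+\frac14)^{1/2}$. Thus $\psi_m''+(1-m^2t^{-2})\psi_m=0$. The next lemma is proved in the Appendix.

\begin{lemma}\label{zeros}
Let $I\subset\,]\frac25,1[$ be a nonempty open interval. There is a $c>0$ such that, for all large $q$ and all $k\in[T,2T]$, there is a set $\mathcal Z\subset[k(1-\kappa/2),k(1-\kappa/4)]$ with the following properties. It has at least $c\kappa T^{19/10}$ elements, their mutual distances are at least $T^{-9/10}$, and each $t\in\mathcal Z$ is a zero of some $\psi_m$ with $m/t\in I$.
\end{lemma}

\begin{proposition}\label{dense}
Almost surely $D$ has the following property. Let $I\subset\,]\frac25,1[$ be a nonempty open interval and let $V_0\in C(\overline D)$ vanish for $r\ge\frac14$. Then for every large $\lambda$ there is an $m$ with $m\lambda^{-1/2}\in I$ such that $H_m(V_0)$ has an eigenvalue $\lambda+O(\lambda^{-1/20})$.
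\end{proposition}

\begin{proof}
\emph{Step 1: quasimodes.} Consider one of the intervals of generation $q$, and translate $z$ so that $z_*=0$. Let $t\in[T/2,2T]$ be a zero of $\psi_m$ with $m/t\ge\frac25$, and let $1\le j\le T^{1/5}$. We claim that $H_m(V_0)$ has an eigenvalue within $O(T^{-3/10})$ of
\[
\Lambda=\alpha^2t^2+(2j+1)\alpha t\omega .
\]

Let $\phi(\varrho)$ be the multiple of $\psi_m(t\varrho)$ with norm $1$ in $L^2(0,1)$. Then $-\phi''+m^2\varrho^{-2}\phi=t^2\phi$, so the norms of $\phi'$ and $\phi''$ in $L^2(\frac14,1)$ are $O(T)$ and $O(T^2)$. For every cutoff function $\vartheta$ we have
\[
\int|(\vartheta\phi)'|^2+(m^2\varrho^{-2}-t^2)\vartheta^2\phi^2=\int\vartheta'^2\phi^2 .
\]
Iterating this with nested cutoffs which vanish for $\varrho\ge0.39$, we see that the norm of $\phi$ in $H^1(0,0.38)$ is $O(T^{-l})$ for every $l$.

Let $G$ be the normalized Hermite function with $-G''+(\alpha t\omega)^2z^2G=(2j+1)\alpha t\omega\,G$. Since $\alpha t\omega$ is of order $T^{1/4}$, the creation and annihilation operators give
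\[
|z^lG|_{L^2}\le C_lT^{-l/40},\qquad|z^lG'|_{L^2}\le C_lT^{(9-l)/40}.
\]
For $|z|\le q^{-4}/4$ set $\beta=1/d=\alpha(1+\omega^2z^2)^{1/2}$. Then
\[
(-\Delta_y+m^2r^{-2}-\Lambda)\bigl(\phi(r\beta(z))G(z)\bigr)
=-2r\beta'\phi'G'-(r\beta''\phi'+r^2\beta'^2\phi'')G .
\]
As $|\beta'|\le C\omega^2|z|$ and $|\beta''|\le C\omega^2$, the right-hand side has $L^2$-norm $O(\omega^2T^{6/5}+\omega^4T^2)=O(T^{-3/10})$ on $\{\frac14<r<d(z)\}$.

Multiply $\phi(r\beta)G$ by $\chi(2q^4z)$ and by a fixed cutoff which vanishes for $r\le\frac14$ and equals $1$ for $r\ge\frac13$. By the preceding estimates, the additional errors are $O(T^{-l})$ for every $l$. The product is in the domain of $H_m(V_0)$, has norm at least $\frac12$, and vanishes wherever $V_0\ne0$. The spectral theorem proves the claim.

\emph{Step 2: one interval.} Fix $I$ and $k\in[T,2T]$, and let $\mathcal Z$ be as in Lemma~\ref{zeros}. Its cardinality is of exact order $\kappa T^{19/10}$. For one interval of generation $q$, let $N$ be the number of pairs $(t,j)$ with $t\in\mathcal Z$, $1\le j\le T^{1/5}$ and
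\begin{equation}\label{hit}
|\alpha t+(j+\tfrac12)\omega-k|\le T^{-11/10}.
\end{equation}
For given $t$, $j$, $\omega$, this inequality describes a subinterval of $[1,1+\kappa]$ of length $2T^{-11/10}/t$. Therefore $c\le\mathbb EN\le C$.

Suppose that two different pairs $(t,j)$ and $(t',j')$ satisfy \eqref{hit}. The separation of $\mathcal Z$ forces $i:=|j-j'|\ge1$. Moreover $|t-t'|\le3iT^{-3/4}$, which leaves $O(iT^{3/20})$ possibilities for $t'$ when $t$, $j$, $j'$ are given. The determinant of the two linear forms in $(\alpha,\omega)$ has modulus at least $ti-(j+1)|t-t'|\ge Ti/4$. So both inequalities hold with probability at most $CT^{-11/5}/(Ti\,\kappa T^{-3/4})$. Summing, we get
\[
\mathbb E\,N(N-1)\le C\,\kappa T^{19/10}\cdot T^{2/5}\cdot T^{3/20}\cdot\kappa^{-1}T^{-49/20}=C .
\]
It follows that $\mathbb P(N\ge1)\ge(\mathbb EN)^2/\mathbb EN^2\ge c$.

\emph{Step 3: all intervals.} Let $k$ run through $T^{-2}\Z\cap[T,2T]$. The probability that, for some such $k$, we have $N=0$ for all $q^2$ intervals is at most $2T^3(1-c)^{q^2}$. This is summable in $q$. By the Borel--Cantelli lemma, almost surely \eqref{hit} can be satisfied for all these $k$ once $q$ is large. This holds simultaneously for all $I$ with rational endpoints. Finally, \eqref{hit} gives $\Lambda=k^2+O(T^{-1/10})$, and $t/k\to1$. Applying this to a rational interval whose closure lies in the given $I$, we obtain the proposition.
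\end{proof}

From now on $D$ is a fixed domain as in Proposition~\ref{dense}. In the rest of this section $V_0$, $W\in C(\overline D)$ are functions with
\begin{equation}\label{VW}
V_0=0\text{ for }r\ge\tfrac14,\qquad W=0\text{ on }\partial D,\qquad W>0\text{ on }D\cap\{r\ge\tfrac14\}.
\end{equation}

\begin{lemma}\label{slopes}
There are $\eps$, $\eta>0$ such that the following holds for all $s\in[0,1]$ and all normalized eigenfunctions $\phi$ of $H_m(V_0+sW)$ with sufficiently large eigenvalue $k^2$.
\begin{enumerate}
\item If $m/k\in[\frac25,\frac12]$, then $\int_DW\phi^2\ge8\eps$.
\item If $m/k\ge1-\eta$, then $\int_DW\phi^2\le\eps$.
\end{enumerate}
\end{lemma}

\begin{proof}
Take a sequence of such eigenfunctions with $k\to\infty$. Along a subsequence $m/k\to\ell$, and the measures $\phi^2dy$ and $k^{-2}\nabla\phi\otimes\nabla\phi\,dy$ converge weakly on $\overline D$ to a probability measure $\mu$ and to a nonnegative matrix measure $\Sigma$. Set $K=1-\ell^2r^{-2}$. Testing the equation with smooth multiples of $\phi$, we get $\operatorname{tr}\Sigma=K\mu$. So $\mu$ is supported in $\{r\ge\ell\}$. The points of $D$ with $r\ge1-\eta$ are within distance $\eta$ of $\partial D$. Hence (2) holds for any given $\eps$ if $\eta$ is small.

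Suppose that (1) fails for every $\eps$. Then there is a sequence as above with $\ell\in[\frac25,\frac12]$ and $\int W\,d\mu\le0$. By \eqref{VW}, $\mu$ and $\Sigma$ are supported on the arc $\partial D\cap\{r\ge\ell\}$. Let $\mathbf n$ be the outer normal and $\mathbf t$ the unit tangent of $\partial D$. Primes denote derivatives by arc length, and $\mathbf n'=\varkappa\mathbf t$. For a smooth vector field $X$, multiply the equation by $2X\cdot\nabla\phi+\phi\operatorname{div}X$. This gives Rellich's identity, and in the limit
\begin{equation}\label{rellich}
2\int DX:d\Sigma+\int X\cdot\nabla K\,d\mu=\lim k^{-2}\int_{\partial D}(X\cdot\mathbf n)\,|\partial_{\mathbf n}\phi|^2 .
\end{equation}

First take $X$ with $X=0$ and $DX=\mathbf n\otimes\mathbf n$ on $\partial D$. This gives $\Sigma(\mathbf n,\mathbf n)=0$, so $\Sigma=(\mathbf t\otimes\mathbf t)K\mu$. Next take $X=\vartheta\mathbf t$ on $\partial D$ with arbitrary $\vartheta$, and then $X=\vartheta\mathbf n$ with $\vartheta\ge0$. We obtain, in the sense of distributions on $\partial D$,
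\[
2(K\mu)'=K'\mu,\qquad(2\varkappa K+\partial_{\mathbf n}K)\mu\ge0 .
\]
At the point given by \eqref{dent} we have $\varkappa\le-1$, $K\ge0.69$ and $\partial_{\mathbf n}K=2\ell^2r^{-3}\le0.69$. So $\mu$ vanishes near that point. On the open arc $\partial D\cap\{r>\ell\}$ the distribution $K\mu$ solves a linear differential equation with smooth coefficients, hence it vanishes there. Thus $\mu$ is carried by the two endpoints, where $K=0$ and $K'\ne0$. Then $K\mu=0$, so $K'\mu=0$ and $\mu=0$, a contradiction.
\end{proof}

\begin{proposition}\label{closing}
Let $n$ be large and $s=n^{-1/40}$. Let $V'$, $V''\in C(\overline D)$ satisfy $|V'-V_0|\le\eps s$ and $|V''-V_0-sW|\le\eps s$. Then every continuous curve in $C(\overline D)$ from $V'$ to $V''$ contains a potential for which gap $n$ is closed.
\end{proposition}

\begin{proof}
Let $\mu_{m,j}(V)$ be the $j$th eigenvalue of $H_m(V)$. It is Lipschitzian in $V$ with constant $1$. If gap $n$ stays open, the set $S=\{(m,j)\mid\mu_{m,j}\le\lambda_n\}$ is constant along the curve.

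Set $\lambda=\lambda_n(V')$. By Weyl's law $\lambda^{-1/20}=O(n^{-1/30})=o(s)$. Proposition~\ref{dense} gives pairs $(m,j)$ and $(m',j')$ with
\[
\mu_{m,j}(V_0)=\lambda-2\eps s+o(s),\qquad\mu_{m',j'}(V_0)=\lambda+2\eps s+o(s),
\]
where $m\lambda^{-1/2}>1-\eta/2$ and $m'\lambda^{-1/2}\in[0.42,0.48]$. Looking at $V'$, we see that $(m,j)\in S$ and $(m',j')\notin S$.

Along the segment $V_0+\sigma W$ each eigenvalue has, for almost every $\sigma$, the derivative $-\int W\phi^2$, where $\phi$ is a normalized eigenfunction. So Lemma~\ref{slopes} gives
\[
\mu_{m,j}(V'')\ge\lambda-4\eps s+o(s),\qquad\mu_{m',j'}(V'')\le\lambda-5\eps s+o(s).
\]
The order of the two eigenvalues is reversed, so $S$ is not constant.
\end{proof}

\section{Some nonlinear constructions}

For symmetric functions the stationary form of \eqref{eqv} is $\Delta_yv+g=0$. By conformal invariance we may study it on the unit disc $\DD$, with variable $\zeta=\zeta_1+i\zeta_2$.

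The second Dirichlet eigenvalue of $\DD$ is double, and it is the first one with angular number $1$. The same holds for the problem $-\Delta e=\mu\vartheta e$ if $\vartheta\colon\DD\to[0,1]$ is radial and close to $1$ in $L^2$. Hence there are an $\eta_0>0$ and a radial $\widehat V\in C_c^\infty(\DD)$, vanishing for $|\zeta|\le4\eta_0$, such that $\ker(\Delta+\widehat V)$ is spanned by
\[
e_1=e(|\zeta|)\,\zeta_1,\qquad e_2=e(|\zeta|)\,\zeta_2/(2\eta_0).
\]
Here $e>0$ on $[0,1[$ and $e=1$ on $[0,4\eta_0]$.

Let $\Psi\colon D\to\DD$ be a conformal map. It extends to a diffeomorphism of the closures. The compact set $D^+=\Psi(\overline D\cap\{r\ge\frac14\})$ omits a point of $\partial\DD$. After composing $\Psi$ with a M\"obius map, we may therefore assume that $D^+$ is so close to the point $1$ that $\widehat V=0$ and $\zeta_1>4\eta_0$ on $D^+$.

Let $\zeta_*=2i\eta_0$. Let $B_0$ and $B_1$ be the disjoint open discs of radius $\eta_0$ about $\zeta_*$ and $2\eta_0$. Let $\chi_\eta\ge0$ be the standard radial mollifier of radius $\eta$ centred at $\zeta_*$.

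\begin{lemma}\label{formal}
There is a smooth function $\widehat g$ on $\overline\DD\times\R$ with compact support, vanishing for $|\zeta|\le4\eta_0$, with the following properties. We have $\widehat g=\widehat Vv+A_2(\zeta)v^2+O(v^3)$, where $A_2=1$ on $D^+$. For small $p\in\R^2$ there are smooth functions $\Phi(p,\zeta)=p_1e_1+p_2e_2+O(|p|^2)$ and $b(p)\in\R^2$ with
\begin{equation}\label{border}
\Delta\Phi+\widehat g(\zeta,\Phi)=b_1\partial_1\chi_{\eta_0}+b_2\chi_{\eta_0},\qquad
\Phi|_{\partial\DD}=0,\qquad(\partial_1\Phi,\Phi)(p,\zeta_*)=p,
\end{equation}
and $b$ vanishes to infinite order at $p=0$.
\end{lemma}

\begin{proof}
Let $\widehat g$ have the Taylor series $\widehat Vv+\sum_{j\ge2}A_jv^j$. The matrix of the scalar products of $\partial_1\chi_{\eta_0}$, $\chi_{\eta_0}$ with $e_1$, $e_2$ is $\operatorname{diag}(-1,1)$. So the implicit function theorem solves \eqref{border} for $(\Phi,b)$, with $b=O(|p|^2)$. The terms of degree at most $j$ in $b$ depend only on $A_2,\dots,A_j$.

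Let $E(p)=\int(\frac12|\nabla\Phi|^2-\int_0^\Phi\widehat g\,dv)$. By \eqref{border}, $\nabla E=M(p)b(p)$, where $M$ is a smooth matrix and $M(0)=\operatorname{diag}(1,-1)$. Suppose that $b=O(|p|^j)$. Then the term of degree $j$ in $M(0)b$ is the gradient of a homogeneous polynomial of degree $j+1$. Testing \eqref{border} with $e_1$ and $e_2$, we see that adding a function $A$ to $A_j$ subtracts
\[
\frac1{j+1}\int A\,(p_1e_1+p_2e_2)^{j+1}
\]
from this polynomial. The functions $e_1^ie_2^{j+1-i}$, $0\le i\le j+1$, are linearly independent on every disc. So we can achieve $b=O(|p|^{j+1})$ with an $A$ supported in a fixed disc disjoint from $D^+\cup\{|\zeta|\le4\eta_0\}$.

Begin with a smooth $A_2$ equal to $1$ on $D^+$ and to $0$ for $|\zeta|\le4\eta_0$, and with $A_j=0$ for $j>2$. Correct the coefficients successively, and apply Borel's lemma.
\end{proof}

By means of $\Psi$ we regard functions on $\DD$ as symmetric functions on $\Omega$, and subsets of $\DD$ as rotation invariant subsets of $\Omega$. Set
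\[
g_0=|\Psi'|^2\,\widehat g,\qquad V_0=|\Psi'|^2\,\widehat V,\qquad W=2|\Psi'|^2A_2e_1 .
\]
Then \eqref{VW} holds.

Let $a_0$ be a large number, to be fixed in Lemma~\ref{start}. A \emph{path} is a smooth even function $v(\tau,x)$ on $]a_0,\infty[\times\overline\Omega$ which vanishes on $\partial\Omega$. Supports are taken relative to this set. Given a smooth function $\eps(\tau)\ge0$, to be thought of as the speed $d\tau/dt$, we define the \emph{defect} and the \emph{potential} of $v$ by
\begin{equation}\label{defect}
\rho=\eps\,\partial_\tau v-\Li v-g_0(x,v),\qquad V[v,\eps]=\partial_vg_0(x,v)+\frac{\partial_\tau\rho}{\partial_\tau v}.
\end{equation}
The potential is defined whenever $\partial_\tau v\ne0$ on $\supp\rho$, the quotient being $0$ off $\supp\rho$. Observe that
\begin{equation}\label{quot}
V[v,0]=-\Li Z/Z\quad\text{wherever }Z:=\partial_\tau v\ne0 .
\end{equation}

Fix $\beta\in C_c^\infty(]-\frac12,\frac12[)$ with $\beta(0)=1$ and $0\le\beta(\sigma)\le1-\sigma^2$, and set
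\[
p_1(\tau)=\sum_{n\ge1}n^{-1/40}\beta(\tau-n),\qquad p_2(\tau)=1/\tau .
\]
For $\eta\le\eta_0$ let $\Gamma_\eta$ be the Newtonian potential of $\chi_\eta-\chi_{\eta_0}$. It is supported in $\overline{B_0}$, because this density is radial about $\zeta_*$ and has mass zero. Our basic path is
\[
U(\tau)=\Phi(p(\tau))+b_1(p(\tau))\,\partial_1\Gamma_{\tau^{-3}}+b_2(p(\tau))\,\Gamma_{\tau^{-3}}.
\]
The function $b(p(\tau))$ is negligible, and the derivatives of $\Gamma_{\tau^{-3}}$ grow at most polynomially. So $U-\Phi(p(\tau))$ is negligible. As $\widehat g=0$ on $B_0$, the defect of $U$ for $\eps=0$ is $-|\Psi'|^2(b_1\partial_1\chi_{\tau^{-3}}+b_2\chi_{\tau^{-3}})$. It is negligible and supported in the \emph{tube}
\[
\T=\{\,(\tau,x)\mid\tau>a_0,\ |\zeta-\zeta_*|<2\tau^{-3}\,\}.
\]
Since $\Phi(p,\zeta_*)=p_2$, we have $\partial_\tau U=-\tau^{-2}+O(\tau^{-3})$ in $\T$. Consequently
\[
V[U,0](\tau)=V_0+p_1(\tau)W+O(p_1(\tau)^2+1/\tau).
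\]
Now $p_1(n)=n^{-1/40}$ and $p_1(n+\frac12)=0$. By Proposition~\ref{closing}, for every large $n$
\begin{equation}\label{taun}
\text{gap $n$ of $V[U,0](\tau_n)$ is closed for some }\tau_n\in[n,n+\tfrac12].
\end{equation}

Choose $\gamma>0$ such that $\Delta_y+V_0$ on $L^2(D)$ has no spectrum in $[-4\gamma,0[$. In what follows $a$ is a large integer. In particular, \eqref{taun} holds for $n\ge n_0:=a+1$, and $|\partial_vg_0(x,U)-V_0|\le\gamma/2$ for $\tau\ge a-1$. We first modify $U$ so that it starts at a state with many unstable directions.

\begin{lemma}\label{start}
If $a$ is large, there are numbers $a-1<a_0<a_1<a$ and $\delta_0>0$, an open set $\T'=\,]a_0,a[\times O'$ with $O'\subset B_1$, and a symmetric path $\widetilde U$ with $\supp(\widetilde U-U)\subset\T'$, such that:
\begin{enumerate}
\item $\lambda_{n_0}(V[\widetilde U,0](a_1))<0$;
\item if a path $v$ satisfies
\begin{equation}\label{adm}
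|v-\widetilde U|+|\partial_\tau(v-\widetilde U)|\le\delta_0\tau^{-3},
\end{equation}
then, for all $(\tau,x)\in\T\cup\T'$, we have $\partial_\tau v(\tau,x)\le-\delta_0\tau^{-2}$ and $v(\sigma,x)\ne v(\tau,x)$ for every $\sigma\ne\tau$.
\end{enumerate}
\end{lemma}

\begin{proof}
On $B_1$ we have $U=\Phi(p(\tau))$ and $\partial_{p_1}\Phi\ge\eta_0/2$. The function $Z_0=\partial_{p_2}\Phi(p(a))$ is harmonic in $B_1$ and $C^1$-close to $\zeta_2/(2\eta_0)$. So it has a regular zero in $B_1$. Let $O=\{\zeta\in B_1\mid Z_0>0\}$. As $p_1'(a)=0$, we have $\partial_\tau U(a)=-a^{-2}Z_0$ on $B_1$.

For $\tau>a$ set $s_i=p_i(a)-p_i(\tau)>0$. If $\tau\le a+\frac12$, then $s_1\ge a^{-1/40}(\tau-a)^2$ and $s_2\le a^{-2}(\tau-a)$. Otherwise let $n\ge a+1$ be an integer nearest to $\tau$; then $s_1\ge a^{-1/40}-n^{-1/40}\ge a^{-1}-n^{-1}\ge s_2/2$. In both cases $s_2^2\le2s_1/a$. For large $a$, Taylor's formula therefore gives
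\begin{equation}\label{below}
U(\tau)-U(a)\le-\tfrac12\eta_0s_1+C(s_1^2+s_2^2)\le-\tfrac14\eta_0s_1\quad\text{on }O .
\end{equation}

Take $\alpha\in C_c^\infty(B_1)$ equal to $1$ near the regular zero of $Z_0$. Let $\phi$ satisfy $\frac12\le\phi\le1$ and $1-\phi\in C_c^\infty(O)$. Let $V_\phi=-\Delta(\phi Z_0)/(\phi Z_0)$ on $O$, and $V_\phi=0$ elsewhere. For $Z>0$ we have Picone's identity
\[
|\nabla\psi|^2+\psi^2\Delta Z/Z=Z^2|\nabla(\psi/Z)|^2+\operatorname{div}(\psi^2\nabla Z/Z).
\]
Apply it on $O$ to $(\phi\alpha,\phi Z_0)$ and to $(\alpha,Z_0)$, and subtract. This gives
\begin{equation}\label{picone}
\int_{B_1}|\nabla(\phi\alpha)|^2-V_\phi(\phi\alpha)^2=\int_{B_1}|\nabla\alpha|^2-\int_O(1-\phi^2)Z_0^2|\nabla(\alpha/Z_0)|^2 .
\end{equation}
The function $|\nabla Z_0|^2/Z_0^2$ is not integrable on $O$ near the regular zero. So we can fix $\phi$ such that \eqref{picone} is less than $-n_0^2\int_Dr^{-2}\alpha^2\,dy$.

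Choose an open $O'$ with $\supp(1-\phi)\subset O'\Subset O$. Choose $a_0<a$ and $\eta>0$ such that $\partial_\tau U<0$ on $[a_0,a+\eta]\times\overline{O'}$. For $a_1\in\,]a_0,a[$ let $\vartheta\colon\R\to[0,1]$ be smooth, equal to $1$ on $]-\infty,a_1]$ and supported in $]-\infty,a[$. Set
\[
\widetilde U(\tau)=U(\tau)+(\phi-1)\int_a^\tau\vartheta(\sigma)\,\partial_\sigma U(\sigma)\,d\sigma .
\]
Then $\partial_\tau\widetilde U(a_1)=\phi\,\partial_\tau U(a_1)$. By \eqref{quot}, $V[\widetilde U,0](a_1)\to|\Psi'|^2V_\phi$ uniformly on $B_1$ as $a_1\to a$. Hence, for $a_1$ near $a$, the test function $\phi\alpha$ shows that each of $H_1,\dots,H_{n_0}$ has a negative eigenvalue. This proves (1).

We have $\partial_\tau\widetilde U\le-c$ on $]a_0,a+\eta]\times O'$. By \eqref{below}, $\widetilde U(\sigma)\le\widetilde U(a)-c$ on $O'$ for $\sigma\ge a+\eta$. This proves (2) on $\T'$ if $\delta_0$ is small. For $(\tau,x)\in\T$ and any $\sigma>a_0$ we have
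\[
v(\sigma,x)=\sigma^{-1}+O(\tau^{-3}+\sigma^{-3}),\qquad\partial_\sigma v(\sigma,x)=-\sigma^{-2}+O(\tau^{-3}+\sigma^{-3}),
\]
with constants independent of $a$. So $\partial_\sigma v\le-\frac12\sigma^{-2}$ for $\sigma\le2\tau$, and $v(\sigma,x)<v(\tau,x)$ for $\sigma\ge2\tau$. This proves (2) on $\T$.
\end{proof}

By property (2), inside the tubes the value $v(\tau,x)$ determines $\tau$. This allows us to absorb the defect into an autonomous nonlinearity.

\begin{lemma}\label{realize}
Let $v$ be a path satisfying \eqref{adm}, and let $v-\widetilde U$ and $\eps$ be negligible. Suppose that the defect $\rho$ is supported in $\T\cup\T'$. Then there is a smooth $g$ on $\overline\Omega\times\R$ such that
\[
\eps\,\partial_\tau v=\Li v+g(x,v)\quad\text{and}\quad\partial_vg(x,v)=V[v,\eps]\qquad\text{for }\tau\ge a_1 .
\]
\end{lemma}

\begin{proof}
By Lemma~\ref{start}, the map $\mathcal J(\tau,x)=(x,v(\tau,x))$ is a diffeomorphism of $\T\cup\T'$ onto an open set, and $\mathcal J$ sends no other point into this set. Use a partition of unity in $\tau$, with uniformly bounded derivatives, to write $\rho=\sum_j\rho_j$ for $\tau\ge a_1$, where $\rho_j$ has compact support in $(\T\cup\T')\cap\{|\tau-j|<1\}$. Extend $\rho_j\circ\mathcal J^{-1}$ by zero to a smooth function.

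The defect is negligible, and each derivative of $\mathcal J^{-1}$ grows at most polynomially in $\tau$. So the series $g=g_0+\sum_j\rho_j\circ\mathcal J^{-1}$ converges in every $C^l$. Both identities follow from \eqref{defect}.
\end{proof}

The next result shows that $U$ can be traversed, approximately, with arbitrarily small positive speed.

\begin{proposition}\label{slow}
Let $\delta\colon[a_0,\infty[\to\,]0,\infty[$ be continuous. There are a negligible function $\eps(\tau)$ and a negligible symmetric path $\tilde u$ with the following properties. Both vanish for $\tau\le a_1$, and $\eps>0$ for $\tau>a_1$. Both are bounded by $\delta(\tau)$, together with their derivatives of order at most three. The defect of $U+\tilde u$ for the speed $\eps$ is supported in $\T$.
\end{proposition}

\begin{proof}
We work on $D$, and primes denote derivatives in $\tau$. Set
\[
\A(\tau)=\Delta_y+\partial_vg_0(y,U),\qquad N(\tilde u)=g_0(y,U+\tilde u)-g_0(y,U)-\partial_vg_0(y,U)\tilde u .
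\]
Since $D$ is two-dimensional, $N$ is smooth from $H^1_0$ to $L^2$. The operator $\A(\tau)$ has no spectrum in $[-3\gamma,-\gamma]$. Its spectral projection $P(\tau)$ for $]-\gamma,\infty[$ has finite rank and bounded derivatives. Fix a constant $\Lambda$ with $\A-\Lambda P\le-3\gamma$.

Write $\chi=\chi_{\tau^{-3}}$. If an element of $\ran P$ vanishes on an open set, then so do its images under the powers of $\A$, and hence its eigencomponents. By unique continuation it is zero. Thus $P\chi P$ is invertible on $\ran P$. The operator $R=\chi(P\chi P)^{-1}P$ depends smoothly on $\tau$ and satisfies $PR=P$. Its range consists of smooth functions supported in $\supp\chi$.

Choose a smooth $\vartheta\colon[a_1,\infty[\to[0,1]$, with all derivatives bounded, which vanishes only at $a_1$. By a diagonal argument we can make it decay so fast that each of the countably many functions $\tau$, $1/\delta(\tau)$ and $\|\partial_\tau^iR(\tau)\|_{L^2\to C^j}$ is $O(1/\vartheta)$. Set
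\[
\eps=\eps_0e^{-1/\vartheta},\qquad0<\eps_0\le1 .
\]
All constants below are independent of $\eps_0$. We have $|\partial_\tau^j\eps|\le C_j\eps\vartheta^{-2j}$. Let $\tau(t)$ solve $\dot\tau=\eps(\tau)$; it maps $\R$ onto $]a_1,\infty[$. We look for a bounded solution on $\R$ of
\begin{equation}\label{slowEq}
\partial_t\tilde u=(\A-\Lambda P)\tilde u+(1-R)\bigl(N(\tilde u)-\eps U'\bigr)-\eps RP'\tilde u .
\end{equation}

The evolution operator of $\A-\Lambda P$ from time $s$ to time $t$ maps $L^2$ to $H^1_0$ with norm at most $C(1+(t-s)^{-1/2})e^{-3\gamma(t-s)}$. Every weight $\varpi=\eps^j\vartheta^{-l}$ satisfies $|\frac d{dt}\log\varpi|\le C_{j,l}\eps\vartheta^{-2}$. This is at most $\gamma$ when $\tau$ is outside a compact subinterval of $]a_1,\infty[$ independent of $\eps_0$. On that subinterval $\varpi$ varies by a bounded factor. Hence
\begin{equation}\label{weight}
\varpi(s)\le C_{j,l}\,e^{\gamma(t-s)}\varpi(t),\qquad s\le t .
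\end{equation}
So variation of constants from $-\infty$ preserves bounds of the form $O(\varpi)$.

For $\tilde u=0$ the last two terms of \eqref{slowEq} are $O(\eps/\vartheta)$. On a ball $|\tilde u|_{H^1}\le C\eps/\vartheta$ they have Lipschitz constant $O(\eps\vartheta^{-2})=O(\eps_0)$. For small $\eps_0$ the contraction principle gives a solution in such a ball, and the linearization of \eqref{slowEq} along it still has decay rate $2\gamma$.

We claim that for every $j$ there is an $l$ with $|\partial_t^j\tilde u|_{H^1}\le C\eps^{j+1}\vartheta^{-l}$. Suppose this is known for orders less than $j$. By local parabolic regularity $\partial_t^j\tilde u$ is bounded in $H^1_0$. It solves the linearized equation with a source made of derivatives of the coefficients and of lower derivatives of $\tilde u$. Each $t$-derivative of a coefficient contributes a factor $\eps$, up to powers of $\vartheta$. So the source is $O(\eps^{j+1}\vartheta^{-l})$, and \eqref{weight} proves the claim.

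Since $\partial_\tau=\eps^{-1}\partial_t$, every $\partial_\tau^j\tilde u$ is $O(\eps\vartheta^{-l})$ in $H^1$ for some $l$. Elliptic regularity applied to \eqref{slowEq} gives such a bound in every $C^i(\overline D)$. But $\eps\vartheta^{-l}=O(\eps_0\vartheta^{l'})$ for all $l'$. Hence $\eps$ and $\tilde u$ extend smoothly by zero to $\tau\le a_1$ and are negligible. They satisfy the required bounds if $\eps_0$ is small.

Finally, $PR=P$ and $(1-P)P'=P'P$ give $\partial_t(P\tilde u)=(\A-\Lambda P+\eps P')P\tilde u$. For small $\eps_0$ this equation has no nonzero bounded solution on $\R$, so $P\tilde u=0$. By \eqref{slowEq}, the defect of $U+\tilde u$ for the speed $\eps$ is then the defect of $U$ for the speed $0$, minus $R(N(\tilde u)-\eps U'+\eps P'\tilde u)$. Both terms are supported in $\T$.
\end{proof}

\section{Conical intersections and the nonexistence of inertial manifolds}

We now perturb $\widetilde U$ inside $\T$, keeping it even but giving up the symmetry. Let $v$ be a path satisfying \eqref{adm}, with $v-\widetilde U$ supported in $\T$. Fix $\tau$, and write $V=V[v,0](\tau)$ and $Z=\partial_\tau v(\tau)$. The section $\T_\tau$ of $\T$ is a thin solid torus on which $Z<0$.

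Add to $v$ an even $Y\in C_c^\infty(\T)$, and set $X=\partial_\tau Y(\tau)$. Every even $X\in C_c^\infty(\T_\tau)$ arises in this way. By \eqref{quot} the potential becomes $-\Li(Z+X)/(Z+X)$ in $\T_\tau$ and is unchanged elsewhere. So the first variation of the reduced matrix on an eigenspace $E$ of $H(V)$ is the quadratic form
\[
\mathfrak q_X(\phi)=\int_{\T_\tau}X\,(\Li+V)(\phi^2/Z),\qquad\phi\in E .
\]
The next lemma is the main reason for working with odd functions.

\begin{lemma}\label{forms}
Every form $\phi\mapsto\phi(x)^2$ on $E$, with $x\in\T_\tau$, equals some $\mathfrak q_X$. Every quadratic form on a two-dimensional subspace of $E$ is the restriction of some $\mathfrak q_X$.
\end{lemma}

\begin{proof}
Let $(\phi_i)$ be a basis of $E$. Suppose that the symmetric matrix $(Q_{ij})$ annihilates all forms $\mathfrak q_X$, and set $h=\sum Q_{ij}\phi_i\phi_j$. The even function $(\Li+V)(h/Z)$ is orthogonal to all even test functions, so it vanishes in $\T_\tau$. Since the $\phi_i$ are odd, $h/Z$ and its gradient vanish on the section $\theta=0$. By unique continuation $h=0$ on $\T_\tau$. Thus $(Q_{ij})$ annihilates the forms $\phi(x)^2$, and the first assertion follows by duality.

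Suppose the restrictions of the forms $\phi(x)^2$ to the span of two independent $\phi_1$, $\phi_2\in E$ do not span all forms. Then a nonzero binary quadratic form vanishes at $(\phi_1(x),\phi_2(x))$ for all $x\in\T_\tau$. Its zero set lies in the union of two lines. So a nonzero element of $E$ vanishes on an open set, which is impossible.
\end{proof}

For $n\ge n_0$ set $\sigma_n=n-\frac14$, so that $a<\sigma_n<\tau_n<\sigma_{n+1}$.

\begin{proposition}\label{family}
There are paths $Y$ and $Y_n$, $n\ge n_0$, supported in $\T$, with $Y_n$ supported in $\{\sigma_n<\tau<\sigma_{n+1}\}$, such that for every sequence $\xi=(\xi_n)_{n\ge n_0}$ in $[-1,1]$ the path
\[
U_\xi=\widetilde U+Y+\sum_n\xi_nY_n
\]
and its potential $V_\xi=V[U_\xi,0]$ have the following properties.
\begin{enumerate}
\item $U_\xi-\widetilde U$ is negligible, and $U_\xi$ satisfies \eqref{adm} with $\delta_0/2$ in place of $\delta_0$.
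\item $\lambda_{n_0}(V_\xi(a_1))<0$, and gap $n_0$ is open on $[a_1,\sigma_{n_0}]$.
\item On $[\sigma_n,\sigma_{n+1}]$ the gaps $n-1$ and $n+1$ are open, and gap $n$ is open unless $(\tau,\xi_n)=(\tau_n,0)$.
\item There are unit eigenfunctions $\phi_n^-$ at $\sigma_n$ and $\phi_n^+$ at $\sigma_{n+1}$, for the eigenvalue $\lambda_n$, such that for $\xi_n=\pm1$ the continuation of $\phi_n^-$ along $[\sigma_n,\sigma_{n+1}]$ ends at $\xi_n\phi_n^+$.
\end{enumerate}
\end{proposition}

\begin{proof}
We make a locally finite family of compactly supported modifications. Each can be made as small as we like in any $C^l$-norm. Taking those near $\tau=n$ sufficiently small in $C^n$, we obtain (1) and keep the inequality in Lemma~\ref{start}(1).

\emph{Step 1: a double eigenvalue at $\tau_n$.} By \eqref{taun}, the eigenspace $E$ of $\lambda_n$ at $\tau_n$ belongs to indices $i,\dots,i+d-1$ which include $n$ and $n+1$. By unique continuation there are $x_1,\dots,x_d\in\T_{\tau_n}$ such that the evaluations at these points form a basis of $E^*$. By Lemma~\ref{forms} there is an $X_0$ with $\mathfrak q_{X_0}=\sum c_l\phi(x_l)^2$, where $n-i$ of the $c_l$ are negative, two are zero and the others are positive. There are also $X_1$, $X_2$ whose forms restrict to a basis of the traceless forms on $\ker\mathfrak q_{X_0}$.

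For $X=s(X_0+\alpha_1X_1+\alpha_2X_2)$ the reduced matrix is $\lambda_n+sM(s,\alpha)$, where $M$ is smooth and $M(0,\alpha)$ represents $\mathfrak q_{X_0+\alpha_1X_1+\alpha_2X_2}$. Reduce $M$ once more, to its two eigenvalues near $0$. The traceless part of the resulting $2\times2$ matrix vanishes at $(0,0)$ and has invertible $\alpha$-derivative there. So it vanishes along a curve $\alpha=\alpha(s)$. Taking $s>0$ small, we achieve
\[
\lambda_{n-1}<\lambda_n=\lambda_{n+1}<\lambda_{n+2}\quad\text{at }\tau_n .
\]

Let $\mathbf m\in\R^2$ be the traceless part of the reduced matrix of $\lambda_n$, $\lambda_{n+1}$ near $\tau_n$. By Lemma~\ref{forms}, its derivative with respect to $X$ is onto at $\tau_n$. Adding a small term which equals $(\tau-\tau_n)^2X'$ near $\tau_n$, we achieve $\partial_\tau\mathbf m(\tau_n)\ne0$. Then, for some small $\eta_n>0$, the gaps $n-1$, $n$, $n+1$ are open for $0<|\tau-\tau_n|\le2\eta_n$.

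\emph{Step 2: opening the gaps elsewhere.} Let $J$ be one of the intervals $[\tau_{n-1}+2\eta_{n-1},\tau_n-2\eta_n]$, where for $n=n_0$ the left endpoint is $a_1$. Consider the triples $(\tau,\phi_1,\phi_2)$ in which $\tau\in J$ and $\phi_1$, $\phi_2$ are orthonormal eigenfunctions with a common eigenvalue at most $\lambda_{n+2}$. They form a compact set. By Lemma~\ref{forms} there is a finite-dimensional space $\mathcal Y$ of perturbations, supported near $J$ and away from all intervals $|\tau-\tau_l|\le\eta_l$, whose forms give all quadratic forms on the span of each such pair. By compactness, this remains true after a small element of $\mathcal Y$ is added to the path.

Fix $i\le n+1$ and $d\ge2$. Consider the $(\tau,Y)\in J\times\mathcal Y$, with $Y$ small, for which $\lambda_i=\dots=\lambda_{i+d-1}$ has multiplicity exactly $d$. Locally they satisfy the equations $M_{11}=M_{22}$ and $M_{12}=0$ for the reduced matrix $M$, and these equations define a submanifold of codimension two. Countably many such submanifolds cover all these sets, and their projections to $\mathcal Y$ have measure zero. Thus an arbitrarily small perturbation opens the gaps $1,\dots,n+1$ on $J$. It keeps open the gaps considered in Step 1. Let $Y$ be the sum of all modifications made so far.

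\emph{Step 3: unfolding.} By Lemma~\ref{forms} we can choose $Y_n$ so that $(\tau,\xi_n)\mapsto\mathbf m$ is a local diffeomorphism at $(\tau_n,0)$. After multiplying $Y_n$ by a small constant we have (3). So the eigenspaces of $\lambda_n$ form a line bundle over the rectangle $[\sigma_n,\sigma_{n+1}]\times[-1,1]$ with the point $(\tau_n,0)$ removed.

When a traceless symmetric $2\times2$ matrix winds once around $0$, its eigenvectors turn through the angle $\pi$. Hence continuation around the boundary of the rectangle reverses the sign of the eigenfunction. On the sides $\tau=\sigma_n$ and $\tau=\sigma_{n+1}$ the operator does not depend on $\xi_n$. This proves (4).
\end{proof}

\begin{theorem}\label{climb}
There are a smooth $g$ and a full solution $v$ of \eqref{eqv} which converges in $C^1(\overline\Omega)$ as $t\to-\infty$ and tends to $0$ in $C^1(\overline\Omega)$ as $t\to\infty$, with the following properties. The potential $\V(t)=\partial_vg(x,v(t))$ tends uniformly to $V_0$ as $t\to\infty$. The equation $w_t=\Li w+\V w$ has an odd full solution with $w(t)\ne0$ for $t\ge0$ and, for some $\mu>0$,
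\[
|w(t)|_{H^1}\le Ce^{\mu t}\quad\text{for }t\le0,\qquad
\tfrac d{dt}\log|w(t)|_{L^2}\to-\infty\quad\text{as }t\to\infty .
\]
\end{theorem}

\begin{proof}
\emph{Step 1: the orbits.} Let $\eps$ and $\tilde u$ be given by Proposition~\ref{slow}, for a function $\delta$ to be chosen, and set $v_\xi=U_\xi+\tilde u$. If $\delta$ is small, $v_\xi$ satisfies \eqref{adm}. Its defect for the speed $\eps$ is supported in $\T\cup\T'$, because it agrees with that of $U+\tilde u$ outside $\supp(U_\xi-U)$.

Let $\dot\tau=\eps(\tau)$ and $\tau(0)=\sigma_{n_0}$, and define $t_n$ by $\tau(t_n)=\sigma_n$. By Lemma~\ref{realize}, $v_\xi(\tau(t))$ solves \eqref{eqv} for a smooth $g=g_\xi$. The potential of its linearization is $\V_\xi(t)=V[v_\xi,\eps](\tau(t))$. The solution and the potential have the asserted limits. It remains to choose $\xi$ and $w$.

By \eqref{defect}, $|V[v_\xi,\eps](\tau)-V_\xi(\tau)|\le C(\tau)\delta(\tau)$, where $C(\tau)$ is locally bounded and independent of $\xi$ and $\delta$. On $[\sigma_n,\sigma_{n+1}]$ both potentials depend only on $\xi_n$, and on $[a_1,\sigma_{n_0}]$ they do not depend on $\xi$. So we can fix $\delta$ with $C(\tau)\delta(\tau)\le1$ such that Lemma~\ref{cone} applies
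\begin{itemize}
\item on $]-\infty,0]$ to gap $n_0$, and the right-hand side of \eqref{growth} exceeds some $\mu>0$ for $t$ near $-\infty$;
\item on $[t_n,t_{n+1}]$ to the gaps $n-1$ and $n+1$, for all $\xi_n$;
\item on $[t_n,t_{n+1}]$ to gap $n$, for $\xi_n=\pm1$.
\end{itemize}
Below, projections and cones at time $t$ are those of $V_\xi(\tau(t))$, and solutions are those of \eqref{lin} with $\V=\V_\xi$. Until Step 5 we fix $N\ge n_0$ and set $\xi_n=0$ for $n>N$.

\emph{Step 2: adjoint solutions.} We define spaces $\F_N\supset\dots\supset\F_{n_0-1}$ of adjoint solutions on $]-\infty,t_{N+1}]$ such that $\dim\F_n=n$ and the nonzero elements of $\F_n$ lie in $\C_n\setminus\{0\}$ at time $t_{n+1}$.

Let $\F_N$ consist of the $\psi$ with $\psi(t_{N+1})\in\ran P_N$. Given $\F_n$, the map $\psi\mapsto P_n\psi(t_{n+1})$ is an isomorphism of $\F_n$ onto $\ran P_n$. Let $\psi_n$ be the preimage of $\phi_n^+$, and let $\F_{n-1}$ be the preimage of $\ran P_{n-1}$. Then $\F_n=\F_{n-1}\oplus\R\psi_n$. The nonzero elements of $\F_{n-1}$ lie in $\C_{n-1}\setminus\{0\}$ at time $t_{n+1}$, hence on all of $[t_n,t_{n+1}]$. All these objects depend continuously on $\xi$.

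If a solution $w$ is orthogonal to $\F_{n-1}$, then
\begin{equation}\label{low}
|P_{n-1}w(t)|_{L^2}\le\tfrac1{10}|w(t)|_{L^2},\qquad t\in[t_n,t_{n+1}].
\end{equation}
Indeed, choose $\psi\in\F_{n-1}$ with $P_{n-1}\psi(t)=P_{n-1}w(t)$. At time $t$ we then have
\[
|P_{n-1}w|^2_{L^2}=-\langle w,\psi-P_{n-1}\psi\rangle\le\tfrac1{10}|w|_{L^2}|P_{n-1}w|_{L^2}.
\]

\emph{Step 3: forward solutions.} Let $\mathcal W$ be the $n_0$-dimensional space of solutions on $[-N,\infty[$ with $w(-N)\in\ran P_{n_0}$. Let $w\in\mathcal W\setminus\{0\}$. Since $\C_n\subset\C_{n+1}$ at time $t_n$, Lemma~\ref{cone} and induction give
\begin{equation}\label{high}
w\in\C_{n_0}\setminus\{0\}\text{ on }[-N,0],\qquad w\in\C_{n+1}\setminus\{0\}\text{ on }[t_n,t_{n+1}].
\end{equation}
In particular $w(t_n)\in\C_n$. Together with \eqref{low} this shows that
\begin{equation}\label{nonzero}
w\perp\F_{n-1}\quad\Longrightarrow\quad|\langle w(t_n),\phi_n^-\rangle|\ge\tfrac9{10}|w(t_n)|_{L^2}>0 .
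\end{equation}
Taking $n=n_0$, we see that the $n_0$ linear conditions $w\perp\F_{n_0-1}$, $\langle w(0),\phi_{n_0}^-\rangle=1$ determine a unique $w=w_\xi\in\mathcal W$. It depends continuously on $\xi$, and $1\le|w(0)|_{L^2}\le2$.

\emph{Step 4: the choice of $\xi_{n_0},\dots,\xi_N$.} Set
\[
G_n(\xi)=\langle w_\xi(t_n),\phi_n^-\rangle\,\langle w_\xi,\psi_n\rangle,\qquad n_0\le n\le N .
\]
Suppose that $G_i(\xi)=0$ for all $i<n$. By \eqref{nonzero} and induction, $w\perp\F_{n-1}$, so \eqref{low} holds. Suppose also that $\xi_n=\pm1$. Then $w\in\C_n$ on $[t_n,t_{n+1}]$. If $\phi_n(t)$ is the continuation of $\phi_n^-$, it follows that $|\langle w(t),\phi_n(t)\rangle|\ge\frac9{10}|w(t)|_{L^2}>0$ on this interval. So this scalar product keeps its sign.

Now $\phi_n(t_{n+1})=\xi_n\phi_n^+$ and $|\psi_n(t_{n+1})-\phi_n^+|_{L^2}\le\frac1{10}$. Therefore $\xi_nG_n(\xi)>0$. By Lemma~\ref{miranda} there is a $\xi=\xi^N$ with $G(\xi^N)=0$. The corresponding solution $w^N$ satisfies \eqref{low} for all $n_0\le n\le N$.

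\emph{Step 5: the limit.} By \eqref{high} and \eqref{growth}, $|w^N(t)|_{L^2}\le Ce^{\mu t}$ on $[-N,0]$, with $C$ independent of $N$. Along a subsequence, $\xi^N\to\xi$ coordinatewise. By parabolic smoothing we may also assume that $w^N$ converges in $L^2$, locally uniformly in $t$, to a full solution $w$ for the potential $\V_\xi$. This solution satisfies $|w(t)|_{H^1}\le Ce^{\mu t}$ for $t\le0$. Since $w(0)\in\C_{n_0}\setminus\{0\}$, Lemma~\ref{cone} shows that $w(t)\ne0$ for $t\ge0$. Moreover \eqref{low} holds for every $n\ge n_0$. The potentials are uniformly bounded, so on $[t_n,t_{n+1}]$
\[
\tfrac d{dt}\log|w|_{L^2}\le1-\frac{\langle H(V_\xi)w,w\rangle}{|w|_{L^2}^2}\le C-\tfrac{99}{100}\lambda_n(0).
\]
The right-hand side tends to $-\infty$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{main}]
Let $g$, $v$, $w$ be as in Theorem~\ref{climb}. Set
\[
f(x,u)=\vartheta(u)\bigl(r^{-1/2}g(x,r^{1/2}u)-u/(4r^2)\bigr),
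\]
where $\vartheta\in C_c^\infty(\R)$ equals $1$ near the closure of the range of $r^{-1/2}v$. The cutoff affects neither $v$ nor $w$. Multiplication by $r^{1/2}$ is an isomorphism of $L^2$ and of $H^1_0$, so we may continue to use the variables of \eqref{eqv}.

Let $w_n=w(n)/|w(n)|_{L^2}$. By smoothing and Theorem~\ref{climb},
\begin{equation}\label{fast}
|w(n+1)|_{H^1}\le C|w(n+\tfrac12)|_{L^2}=o(|w(n)|_{L^2}).
\end{equation}
Suppose that $w_n\rightharpoonup w_*$ in $L^2$ along a subsequence. Since $\V(t)\to V_0$, we get $w(n+1)/|w(n)|_{L^2}\to e^{-H(V_0)}w_*$. By \eqref{fast}, $w_*=0$. Thus $w_n\rightharpoonup0$ in $L^2$.

Set $u_n=v(n)$ and $u_n'=v_{h_n}(n)$, where $v_h$ is given by Lemma~\ref{tangent}. These points belong to $\mathcal A$. If the $h_n>0$ are small enough, the points are distinct, tend to $0$ and satisfy \eqref{ratio}, and $(u_n'-u_n)/|u_n'-u_n|_{L^2}-w_n\to0$ in $L^2$. It follows that
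\[
(u_n'-u_n)/|u_n'-u_n|_X\rightharpoonup0\quad\text{in }X,
\]
first for $X=L^2$ and then for $X=H^1_0$. Hence $|P(u_n'-u_n)|=o(|u_n'-u_n|_X)$ for every bounded linear map $P$ of finite rank on $X$. This proves (2).

If a finite-dimensional Lipschitz submanifold contained $\mathcal A$, then near $0\in\mathcal A$ some projection of finite rank would be bi-Lipschitzian on $\mathcal A$. This proves (1). Finally, the flow of a locally Lipschitzian vector field on a compact invariant set has a Lipschitzian time $-1$ map. So (3) follows from \eqref{ratio}.
\end{proof}

\section{Appendix}

We prove Lemma~\ref{zeros}. The main tool is the following case of \cite[Theorem~2]{Hu}. Here $\|\cdot\|$ denotes the distance to $\Z$.

\begin{theorem}[Huang]\label{huang}
Let $F$ be smooth on an open disc $B\subset\R^2$. Suppose that $|\det\nabla^2F|$ lies between two positive constants and that $\nabla F$ is a diffeomorphism onto its image. Then for every $\varphi\in C_c^\infty(B)$ there is a $C$ such that, for all $Q\ge2$ and $\delta\in\,]0,\frac12[$,
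\[
\Bigl|\sum_{\substack{1\le m\le Q,\ \mathbf a\in\Z^2\\ \|mF(\mathbf a/m)\|<\delta}}\varphi(\mathbf a/m)-\tfrac23\,\delta Q^3\int\varphi\Bigr|\le CQ^2\exp(C\sqrt{\log Q}).
\]
\end{theorem}

The expression between the bars is a continuous linear functional of $\varphi$. Apply the Banach--Steinhaus theorem on the Fr\'echet space of smooth functions supported in a fixed compact subset of $B$. It gives constants $C$ and $l$ such that, for all these $\varphi$, the right-hand side may be replaced by
\begin{equation}\label{BS}
C\,|\varphi|_{C^l}\,Q^{41/20}.
\end{equation}

\begin{proof}[Proof of Lemma~\ref{zeros}]
For $0<m<t$ let $S(m,t)=(t^2-m^2)^{1/2}-m\arccos(m/t)$. Then $\partial_tS>0$ and $\partial_t^2S>0$. For $m$, $N>0$ define $h(m,N)$ by $S(m,h)=\pi N/4$. The function $h$ is smooth and homogeneous of degree one, $h_N>0$ and $h_{NN}\ne0$. Choose $x_*>0$ with $1/h(1,x_*)\in I$, and let $I'$ be a short compact interval centred at $x_*$.

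Debye's formula (see \cite{O}) states that, uniformly for $m/t$ in compact subsets of $]0,1[$,
\[
\psi_m(t)=(2/\pi)^{1/2}(1-m^2/t^2)^{-1/4}\bigl(\cos(S(m,t)-\pi/4)+O(1/t)\bigr).
\]
So, for integers $m$, $N$ with $N\equiv3\pmod4$ and $N/m\in I'$, the function $\psi_m$ has a zero $h(m,N)+O(1/m)$. Let $\mathcal P$ be the set of such pairs with
\[
k(1-\kappa/2)+1\le h(m,N)\le k(1-\kappa/4)-1 .
\]
There are at least $cT$ values of $m$ with at least $c\kappa T$ values of $N$ each, so $\#\mathcal P\ge c\kappa T^2$. Set $\delta=T^{-9/10}$. Let $\mathcal N$ be the number of ordered pairs of elements of $\mathcal P$ whose $h$-values differ by at most $\delta$. We claim that
\begin{equation}\label{pairs}
\mathcal N\le C\kappa\delta T^3 .
\end{equation}

Define $F$ near $(x_*,1)$ by $h(x_2,F(x_1,x_2))=h(1,x_1)$. Then $F(x_1,1)=x_1$ and $\partial_1F=h_N(1,x_1)/h_N(1,F/x_2)$. At $(x_*,1)$ Euler's relation gives $\partial_2(F/x_2)=-h/h_N$. Hence at this point
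\[
\partial_1^2F=0,\qquad\partial_1\partial_2F=h\,h_{NN}/h_N^2\ne0 .
\]
So Theorem~\ref{huang} applies on a small disc $B$ about $(x_*,1)$.

Let $(m,N)$, $(m',N')$ be counted by $\mathcal N$. If $I'$ is short and $q$ is large, then $(N/m,m'/m)$ lies in the concentric disc of half the radius. By homogeneity,
\[
|mF(N/m,m'/m)-N'|<C\delta .
\]
In particular, $N'$ is determined by $m$, $N$, $m'$.

Divide the range of $m$ into $O(1/\kappa)$ intervals $]Q,Q+\kappa T]$. For $m$ in one of them, $h(1,N/m)=h(m,N)/m$ is confined to an interval of length $O(\kappa)$, and so is $N/m$. We can therefore choose $\varphi\ge0$, supported in a fixed compact subset of $B$ and equal to $1$ at all the points $(N/m,m'/m)$ in question, with $\int\varphi\le C\kappa$ and $|\varphi|_{C^l}\le C\kappa^{-l}$. Subtract the formulas of Theorem~\ref{huang} for $Q+\kappa T$ and for $Q$, and use \eqref{BS}. This shows that the interval contributes at most $C\kappa^2\delta T^3+C\kappa^{-l}T^{41/20}$ to $\mathcal N$. Since $\delta T^3=T^{42/20}$ and $1/\kappa=T^{o(1)}$, summation gives \eqref{pairs}.

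Now partition $\R$ into intervals of length $\delta$. By the Cauchy--Schwarz inequality, at least
\[
(\#\mathcal P)^2/\mathcal N\ge c\kappa T/\delta=c\kappa T^{19/10}
\]
of them meet $h(\mathcal P)$. Keep every third of these intervals, pick one value $h(m,N)$ in each, and replace it by the nearby zero of $\psi_m$. For large $q$ these zeros form a set $\mathcal Z$ with all the required properties.
\end{proof}

\begin{thebibliography}{99}

\bibitem{BCMS} U. Boscain, F. Chittaro, P. Mason and M. Sigalotti, \emph{Adiabatic control of the Schr\"odinger equation via conical intersections of the eigenvalues}, IEEE Trans. Automat. Control \textbf{57} (2012), 1970--1983.

\bibitem{CT} J.-M. Coron and E. Tr\'elat, \emph{Global steady-state controllability of one-dimensional semilinear heat equations}, SIAM J. Control Optim. \textbf{43} (2004), 549--569.

\bibitem{EKZ} A. Eden, V. Kalantarov and S. Zelik, \emph{Counterexamples to the regularity of Ma\~n\'e projections in the theory of attractors}, Russian Math. Surveys \textbf{68} (2013), 199--226.

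\bibitem{FST} C. Foias, G. R. Sell and R. Temam, \emph{Inertial manifolds for nonlinear evolutionary equations}, J. Differential Equations \textbf{73} (1988), 309--353.

\bibitem{He} D. Henry, \emph{Geometric Theory of Semilinear Parabolic Equations}, Lecture Notes in Math. \textbf{840}, Springer, 1981.

\bibitem{Hu} J.-J. Huang, \emph{The density of rational points near hypersurfaces}, Duke Math. J. \textbf{169} (2020), 2045--2077; arXiv:1711.01390.

\bibitem{K} T. Kato, \emph{Perturbation Theory for Linear Operators}, Springer, 1966.

\bibitem{KZ} A. Kostianko and S. Zelik, \emph{Inertial manifolds for 1D reaction-diffusion-advection systems. Part II: periodic boundary conditions}, Commun. Pure Appl. Anal. \textbf{17} (2018), 285--317.

\bibitem{MS} J. Mallet-Paret and G. R. Sell, \emph{Inertial manifolds for reaction diffusion equations in higher space dimensions}, J. Amer. Math. Soc. \textbf{1} (1988), 805--866.

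\bibitem{MSS} J. Mallet-Paret, G. R. Sell and Z. Shao, \emph{Obstructions to the existence of normally hyperbolic inertial manifolds}, Indiana Univ. Math. J. \textbf{42} (1993), 1027--1055.

\bibitem{O} F. W. J. Olver, \emph{Asymptotics and Special Functions}, Academic Press, 1974.

\bibitem{PoR} P. Pol\'a\v cik and K. P. Rybakowski, \emph{Nonconvergent bounded trajectories in semilinear heat equations}, J. Differential Equations \textbf{124} (1996), 472--494.

\bibitem{P} M. Prizzi, \emph{Dimension of attractors and invariant sets in reaction diffusion equations}, arXiv:1102.4062.

\bibitem{PR} M. Prizzi and K. P. Rybakowski, \emph{Attractors for reaction-diffusion equations on arbitrary unbounded domains}, arXiv:math/0702333.

\bibitem{R1} A. V. Romanov, \emph{Finite-dimensional limiting dynamics for dissipative parabolic equations}, Sb. Math. \textbf{191} (2000), 415--429.

\bibitem{R2} A. V. Romanov, \emph{Three counterexamples in the theory of inertial manifolds}, Math. Notes \textbf{68} (2000), 378--385.

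\bibitem{R3} A. V. Romanov, \emph{On the hyperbolicity properties of inertial manifolds of reaction-diffusion equations}, arXiv:1602.08953.

\bibitem{Z} S. Zelik, \emph{Inertial manifolds and finite-dimensional reduction for dissipative PDEs}, Proc. Roy. Soc. Edinburgh Sect. A \textbf{144} (2014), 1245--1327.

\end{thebibliography}

\end{document}
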